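\documentclass{elsarticle}
\usepackage{enumerate,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\def\ZZ{{\mathbb Z}}\def\RR{{\mathbb R}}\def\ZP{{\mathbb Z_p}}
\def\Qb{{\overline{\mathbb Q}}}\def\Gm{{\mathbb G_m}}
\def\cA{{\mathcal A}}\def\cD{{\mathcal D}}\def\cO{{\mathcal O}}
\def\cH{{\mathscr H}}\def\cC{{\mathcal C}}\def\an{{\mathrm{an}}}\def\dR{{\mathrm{dR}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\begin{document}
\begin{frontmatter}
\title{\large\textbf{On the finiteness of de Rham cohomology of $p$-adic connections in all dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study integrable connections on smooth $p$-adic analytic spaces, with no Frobenius structure and no condition on radii of convergence. In dimension one, Christol and Mebkhout deduced finiteness of de Rham cohomology from the $p$-adic Fuchs theorem. We prove that, in every dimension, a connection has finite dimensional cohomology on all smooth quasi-compact separated dagger spaces mapping to its base if and only if its exponents along annuli are non-Liouville. We then verify this condition for all connections over $\Qb$ obtained from rank one connections by direct images, in particular for those with solvable differential Galois group.
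\end{abstract}
\begin{keyword}
$p$-adic differential equations; $p$-adic exponents; de Rham cohomology; dagger spaces
\end{keyword}
\end{frontmatter}

\section*{Introduction}
Let $K$ be $\mathbb C_p$ or, more generally, a complete algebraically closed extension of $\mathbb Q_p$ with countable value group. The de Rham cohomology of a $p$-adic differential equation can be infinite dimensional: this happens for $ty'=ay$ on an annulus when $a$ is a $p$-adic Liouville number. To isolate this obstruction, Christol and Mebkhout attached an exponent to each differential module satisfying the Robba condition, and proved the $p$-adic Fuchs theorem.

\begin{thm}[\cite{CM97}; see \cite{Ked10}, Chapter 13]\label{fuchs}
Let $M$ be a differential module on an open annulus which satisfies the Robba condition and whose exponent has non-Liouville differences. Then $t\,d/dt$ acts on some basis of $M$ by a constant matrix, whose eigenvalues represent the exponent.
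\end{thm}

This is the basis of their index theorem \cite{CM00}, which Poineau and Pulita extended to equations with arbitrary radii of convergence \cite{PP}. Theorem \ref{fuchs} was generalized by Kedlaya \cite{Ked15}, and carried over to polyannuli by Gachet \cite{Gac} and Wang \cite{Wan22,Wan25}. The finiteness theorem for which it was made did not follow it into higher dimensions. There the known results concern special coefficients: the trivial connection \cite{GK}, overconvergent isocrystals with a logarithmic extension \cite{Shi}, and above all the following.

\begin{thm}[\cite{Ked06}]
The rigid cohomology of an overconvergent $F$-isocrystal on a separated scheme of finite type over a field of characteristic $p$ is finite dimensional.
\end{thm}

The finiteness problem for general connections is discussed in the introduction of \cite{PP}. In this paper we treat it in every dimension. Call a connection $E$ on a smooth $K$-analytic space $X$ \emph{non-Liouville} if, for every morphism $\gamma$ from an open annulus over $K$ to $X$, every subconnection of $\gamma^*E$ satisfying the Robba condition has an exponent consisting of non-Liouville numbers.

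\begin{thm}\label{main}
For a connection $E$ on a smooth $K$-analytic space $X$, the following are equivalent.
\begin{enumerate}[(1)]
\item $E$ is non-Liouville.
\item For every smooth quasi-compact separated dagger space $V$ and every morphism $g:V\to X$, all the spaces $H^i_\dR(V,g^*E)$ are finite dimensional.
\item Assertion (2) holds when $V$ is a closed annulus.
\end{enumerate}
\end{thm}

Nothing is assumed about the radii of convergence of $E$, the reduction of $V$, or the differences of the exponents.

Condition (1) is expected to hold for algebraic connections defined over $\Qb$ (cf.\ \cite{CM00}, Section 7.7). This is a question of transcendence, because the exponents of such a connection need not be algebraic. We answer it for the connections \emph{of rank one origin}, that is, those built from Gauss--Manin connections with arbitrary rank one coefficients (Definition \ref{origin}).

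\begin{thm}\label{main2}
Let $K=\mathbb C_p$, and let $E$ be a connection of rank one origin on a smooth variety over $\Qb$. Then $E^\an$ is non-Liouville, so it satisfies Theorem \ref{main}(2). Moreover, Theorem \ref{fuchs} applies to every subconnection of a pullback of $E^\an$ to an annulus which satisfies the Robba condition.
\end{thm}

This covers, at every prime, the equations with Liouvillian solutions, the exponentially twisted Picard--Fuchs equations and the rigid connections on $\mathbb P^1$.

The paper is arranged as follows. Section 1 contains estimates on annuli. In Section 2 we show that the cohomology of a domain $\{|f_j|<r_j\}$ does not change when $r$ moves near a generic value. The point is that a boundary point of such a domain has an \'etale neighborhood with an annulus as a factor, so that one dimensional theory applies. In Section 3 we bound the Betti numbers at generic radii uniformly, by induction over the faces of the boundary, and pass to the limit. In Section 4 we prove a transcendence measure for residues along annuli and deduce Theorem \ref{main2}.

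Several ideas are borrowed. Approximate inverses are due to Robba \cite{Rob}. Spreading out from a generic fiber by Hadamard's inequality follows Kedlaya \cite{Ked07} and Shiho \cite{Shi}. The \'etale neighborhoods are modeled on those of Berkovich \cite{Ber07}, and the variation of the radius on the non-characteristic deformation lemma of \cite{KS}. Theorem \ref{trans} uses Baker's method; for Tate curves, the transcendence of the numbers in it goes back to Bertrand \cite{Bert}.

\subsection*{Conventions}
\begin{enumerate}[(1)]
\item We put $|p|=p^{-1}$ and $\omega=p^{-1/(p-1)}$. The real absolute value is $|\cdot|_\infty$, and $\Gamma_k$ is the group of $p^k$-th roots of unity. A number $a\notin\ZZ$ is \emph{Liouville} if, for some $c>0$, infinitely many $n\in\ZZ$ satisfy $|a-n|\le e^{-c|n|_\infty}$. Algebraic numbers are non-Liouville.
\item Analytic spaces are separated Berkovich spaces, and smooth ones have no boundary. A \emph{connection} is a vector bundle with an integrable connection. A smooth dagger affinoid $V$ is the intersection of the closed unit polydisc with a smooth closed subspace of a larger open polydisc. Its cohomology is computed with forms defined near $V$.
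\item $L$ is a complete extension of $K$. We write $\cA_L(I)$ for the annulus $|t|\in I$, or the polyannulus if $I$ is a box, and $\cD_L(r)$ for the open disc or polydisc. We omit $L$ if $L=K$. The symbols $\partial=d/dt$ and $\theta=t\partial$ also denote the actions on a connection. The Gauss norm is $|\cdot|_\rho$, and $|\cdot|_J=\max_{\rho\in J}|\cdot|_\rho$. Norms of sections are taken in a fixed basis.
\item A tuple of positive reals is \emph{generic over $L$} if it is multiplicatively independent modulo $|L^\times|$. If $x$ is a point of a $K$-analytic space, tuples generic over $\cH(x)$ are dense, since $|\cH(x)^\times|$ is countable.
\item $d(L'/L)$ is the residual transcendence degree plus the rational rank of $|L'^\times|/|L^\times|$. A point $x\in X$ is \emph{Abhyankar} if $d(\cH(x)/K)=\dim_xX$. \'Etale neighborhoods of a point $x$ correspond, as germs, to finite extensions of $\cH(x)$ (\cite{Ber93}, Theorem 3.4.1).
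\end{enumerate}

\section{Preliminaries}
\subsection{Radii and exponents}
A connection of rank $m$ on $\cA_L(I)$ has, at each $\rho\in I$, $m$ subsidiary generic radii of convergence in $(0,\rho]$. Their multiset is additive in exact sequences. The \emph{Robba condition} says that they all equal $\rho$, for every $\rho$. We use three known facts.
\begin{enumerate}[(R1)]
\item If $\rho$ is generic over $L$, a connection defined near $|t|=\rho$ splits on a small open annulus around $|t|=\rho$ as $M_1\oplus M_2$, where $M_1$ satisfies the Robba condition and no radius of $M_2$ is maximal at any point of the interval. We call $M_1$ the \emph{Robba part}. Indeed, the radii are log-affine near $\rho$ (\cite{Ked16}, Theorem 5.5 and Remarks 5.2, 6.8), so \cite{Ked10}, Theorem 12.4.2 applies.
\item On a disc, the radii of optimal convergence of a connection are constant near every point of type 1 or 4 (\cite{Ked15}; \cite{Ked16}, Remark 6.8).
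\item If the subsidiary radii at $\rho$ of a connection on $\cD_L(r)$ are constant and less than $\rho$ for $\rho$ near $r$, then $\partial$ is bijective on its global sections. Indeed, there is no horizontal section, and the index is $0$ by the index formula for discs \cite{PP}.
\end{enumerate}

Let $M$ be of rank $m$ and satisfy the Robba condition near a closed interval $J$ of positive width. The Dwork--Robba bound (\cite{DGS}, Chapter IV, Section 3) gives
\begin{equation}\label{DR}
\Bigl|\tbinom{\theta}{j}v\Bigr|_\rho\le C(1+j)^m|v|_\rho\qquad(\rho\in J).
\end{equation}
So locally analytic functions of $T\in\ZP$ act on $M$ through their Mahler expansions, compatibly with products. The action of $\zeta^T$, for $\zeta\in\Gamma_k$, is denoted by $\zeta^*$. There are $a_1,\dots,a_m\in\ZP$, a constant $c$, and for all large $k$ a basis $v_{k,1},\dots,v_{k,m}$ of $M$ over $J$ such that
\begin{equation}\label{expo}
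\zeta^*v_{k,i}=\zeta^{a_i}v_{k,i}\quad(\zeta\in\Gamma_k),\qquad |S_k|_J,\ |S_k^{-1}|_J\le p^{ck},
\end{equation}
where $S_k$ is the matrix of this basis. The multiset $A=\{a_i\}$ is an \emph{exponent} of $M$. Up to weak equivalence it is independent of all choices, including $J$, and is compatible with exact sequences, tensor products and duals. Weak equivalence preserves the property that all $a_i$ are non-Liouville. For these facts see \cite{Ked10}, Section 13.5, \cite{Ked15}, Section 3.4, or \cite{Wan22}.

By (R1), $E$ is non-Liouville if and only if the Robba parts of all $\gamma^*E$ at all generic radii have non-Liouville exponents. Hence non-Liouville connections are stable under pullbacks, subquotients and extensions.

\subsection{Polynomials in $\theta$}
For $f\in K[T]$ put $\|f\|=\sup_{\ZP}|f|$, which is the largest norm of a Mahler coefficient. If $\deg f\le D$ and $b\in\ZP$, the identity $\binom{b+x}{j}=\sum_i\binom b{j-i}\binom xi$ shows that $|f|\le\|f\|$ on $|T-b|\le1/D$. So if $f$ vanishes to order $N$ at $b$, then
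\begin{equation}\label{lip}
|f(T)|\le(D|T-b|)^N\|f\|\qquad\text{for }|T-b|\le 1/D\text{ and for }T\in\ZP.
\end{equation}

\begin{lem}\label{decay}
Let $M$, $J$ and $A$ be as above.
\begin{enumerate}[(1)]
\item If $\zeta^*w=\zeta^bw$ for all $\zeta\in\Gamma_k$, then for $f\in K[T]$ and $\rho\in J$,
$$|f(\theta)w|_\rho\le Cp^{mk}|w|_\rho\sup_{|T-b|\le p^{-k}}|f(T)|.$$
\item There is an integer $N\ge1$ with the following property. Let $J_1\Subset J_2\subset J$ be closed intervals and let $D\ge1$. Then there are $C,\epsilon>0$ such that
$$|f(\theta)v|_{J_1}\le Ce^{-\epsilon l}\|f\|\,|v|_{J_2}$$
whenever $l\ge1$, $\deg f\le Dl$, and $f$ vanishes to order at least $N$ at $a+n$ for all $a\in A$ and all integers $-l\le n\le l$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The characteristic function $g=p^{-k}\sum_{\zeta\in\Gamma_k}\zeta^{T-b}$ of $b+p^k\ZP$ fixes $w$, so $f(\theta)w=(fg)(\theta)w$. By Amice's theorem \cite{Ami}, the $j$-th Mahler coefficient of $fg$ has norm at most $|\lfloor j/p^k\rfloor!|$ times the supremum in the statement. Now apply \eqref{DR}.

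(2) Take $N>m+2c$. Expand $v=\sum w_{i,n}$, where $w_{i,n}\in L\,t^nv_{k,i}$. By \eqref{expo}, there is $\eta>1$, depending only on $J_1$ and $J_2$, with
\begin{equation}\label{expand}
|w_{i,n}|_{J_1}\le p^{2ck}\eta^{-|n|_\infty}|v|_{J_2}.
\end{equation}
Use \eqref{DR} for the terms with $|n|_\infty>l$. For the others use (1) and \eqref{lip} with $b=a_i+n$. If $p^k\ge Dl$, we get
$$|f(\theta)v|_{J_1}\le C\max\bigl\{l^mp^{2ck}\eta^{-l},\ l^Np^{(m+2c-N)k}\bigr\}\|f\|\,|v|_{J_2}.$$
For large $l$, take $k=\lfloor\delta l\rfloor$ with $\delta>0$ and $p^{2c\delta}<\eta$. Bounded $l$ are covered by \eqref{DR}.
\end{proof}

\begin{lem}\label{converse}
Let $M$ satisfy the Robba condition near $|t|=\rho$. If $\theta$ has closed image on $M(\cA(I))$ for all small open intervals $I\ni\rho$, then the exponent of $M$ is non-Liouville.
\end{lem}
\begin{proof}
Suppose first that $M$ has a nonzero horizontal section near $\rho$. It generates a trivial subconnection $\cO$. On sections, $\theta M+\cO=\theta M+K$ is closed, so $M/\cO$ satisfies the hypothesis, and we conclude by induction on the rank.

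Otherwise fix a small $I$, with closure $J$. Then $\theta$, and hence each $\theta^N$, is a topological embedding of Fr\'echet spaces. So $|w|_\rho\le C_N|\theta^Nw|_J$. If $a_i$ is Liouville, then for infinitely many $k$ there is $n$ with $|n|_\infty\le c'k$ and $a_i+n\in p^k\ZP$. The section $w=t^nv_{k,i}$ is $\Gamma_k$-invariant, and $p^{-c''k}\le|w|_\rho\le|w|_J\le p^{c''k}$. By Lemma \ref{decay}(1), $|\theta^Nw|_J\le Cp^{(m+c''-N)k}$. This is a contradiction for $N>m+2c''$.
\end{proof}

\begin{lem}\label{coker}
Let $\rho$ be generic over $L$, and let $M$ be the module of germs along $|t|=\rho$ of a connection of rank $m$. The $L$-linear forms on $M/\theta M$ which are continuous on the sections over each closed annulus around $|t|=\rho$ form a space of dimension at most $m$.
\end{lem}
\begin{proof}
By (R1) and Lemma \ref{inverse}(1) below, we may assume that $M$ satisfies the Robba condition. Such a form $\lambda$ is invariant under all $\zeta^*$. So it kills $t^nv_{k,i}$ unless $a_i+n\in p^k\ZP$, and for each $i$ this leaves at most one $n$ with $|n|_\infty<p^k/2$. By \eqref{expand}, the terms with $|n|_\infty\ge p^k/2$ in the expansion of a fixed $v$ contribute $o(1)$ to $\lambda(v)$ as $k\to\infty$. Thus every finite matrix $(\lambda_a(v_b))$ is a limit of matrices of rank at most $m$.
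\end{proof}

\subsection{Approximate inverses}
For a matrix differential operator $Q=\sum Q_j\partial^j/j!$ put $\|Q\|_\rho=\max|Q_j|_\rho\rho^{-j}$. This is the operator norm for $|\cdot|_\rho$, and formal adjunction preserves it. Let $J$ be a closed interval, and let $\Delta$ be either $\cA(J)$ or the closed disc of radius $\max J$. A connection on $\Delta_L$, written in a basis as $P=\partial+G$, is \emph{invertible along $J$} if some $Q$ with coefficients analytic on $\Delta_L$ satisfies $\|1-PQ\|_\rho<1$ and $\|1-QP\|_\rho<1$ for all $\rho\in J$. This means that $P$ is a unit in the completed ring of operators, so it does not depend on the basis.

\begin{lem}[cf.\ \cite{Rob}, Section 2]\label{inverse}
Let $\rho$ be generic over $L$, and let $M$ be a connection near $|t|=\rho$ all of whose radii at $\rho$ are less than $\rho$.
\begin{enumerate}[(1)]
\item $M$ is invertible along every small $J$ around $\rho$, with $\Delta=\cA(J)$.
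\item If $M$ is defined on a disc $\cD_L(r)$, $r>\rho$, and $\partial$ is bijective on its sections there, the same holds with $\Delta$ a disc.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $F$ be the field $\cO(\cA_L([\rho,\rho]))$. The module $F[\partial]^m/F[\partial]^mP$ is the dual of $M\otimes F$. Its separated quotient for the seminorm induced by $\|\cdot\|_\rho$ satisfies $|\partial^j/j!|\le\rho^{-j}$. So this quotient has only maximal radii, and it is zero. Hence $\|1-QP\|_\rho<1$ for some $Q$. The same argument applies to the adjoint, so $P$ is a unit in the completion. Approximate $P^{-1}$ by an operator with Laurent polynomial coefficients. The two inequalities then hold at $\rho$, hence near $\rho$.

(2) The operator $P^{-1}=\sum Q_j\partial^j/j!$ over $\cA_L(J)$ sends polynomials to power series. Applying it to $1,t,t^2,\dots$ shows that each $Q_j$ is a power series. Now truncate.
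\end{proof}

\subsection{Hadamard inequalities}
Let $\psi\ne0$ be analytic on $\eta^{-1}\le|z|\le\eta$, with $\nu$ zeros on $|z|=1$, and let $0<\epsilon<1<\eta$. The supremum of $|\psi|$ is at least $\epsilon^\nu|\psi|_1$ on $|z-1|\le\epsilon$, and at least $\eta^{\nu/2}|\psi|_1$ on the annulus. Hence
\begin{equation}\label{two}
|\psi|_1\le\Bigl(\sup_{|z-1|\le\epsilon}|\psi|\Bigr)^{\delta}\,|\psi|_{[\eta^{-1},\eta]}^{1-\delta},\qquad\text{where }\epsilon^{\delta}\eta^{(1-\delta)/2}=1.
\end{equation}

\begin{lem}[cf.\ \cite{Ked07}, Section 3]\label{hadamard}
Let $y$ be an Abhyankar point of a smooth space $Y$, and let $Y_1$ be an affinoid neighborhood of $y$. Below, $g$ ranges over $\cO(Y_1)$.
\begin{enumerate}[(1)]
\item For each $\epsilon\in(0,1)$ there is a neighborhood $Y_2$ of $y$ with $|g|_{Y_2}\le|g(y)|^{1-\epsilon}|g|_{Y_1}^\epsilon$.
\item There are a neighborhood $Y_2$ of $y$ and a finite set $Z\subset Y_1(K)$ such that, for each neighborhood $Z'\subset Y_1$ of $Z$, some $\delta>0$ satisfies $|g|_{Y_2}\le|g|_{Z'}^\delta|g|_{Y_1}^{1-\delta}$.
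\end{enumerate}
\end{lem}
\begin{proof}
We first find a finite flat map $q$ from a neighborhood of $y$ in $Y_1$ onto a closed polyannulus $\cA(B)$, such that $y$ is the only point over the Gauss point at the center of $B$. Choose functions $w_1,\dots,w_a$ of norm $1$ at $y$ with algebraically independent residues, and $t_1,\dots,t_k$ with generic norms at $y$, where $a+k=\dim Y$. After adding small general linear combinations of local coordinates, they define a map which is \'etale at $y$. This reduces us to the case where they are the coordinates of an affine space.

Then $\{y\}$ is the intersection of the compact sets $\{|w_i|\le1,\ |h(w)|=1,\ |t_j|=|t_j(y)|\}$, where $h$ runs over the polynomials of Gauss norm $1$. One of these sets lies in the interior of $Y_1$. If $a>0$, after a linear change we may take $h$ monic of positive degree in $w_a$. The map $q=(w_1,\dots,w_{a-1},h,t)$, or $q=t$ if $a=0$, has the required property for small $B$.

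If $T^e+\sum c_iT^{e-i}$ is the characteristic polynomial of $g$, then $\max_{q^{-1}(b)}|g|=\max_i|c_i(b)|^{1/i}$. So it suffices to treat functions on $\cA(B)$. There (1) is the log-convexity of Gauss norms. For (2), take a $K$-point $b$ with $|b|$ interior to $B$, and put $Z=q^{-1}(b)$. Applying \eqref{two} in each variable bounds the Gauss norm at $|b|$. Log-convexity then bounds the Gauss norms on any $B'\Subset B$.
\end{proof}

\section{Local constancy of de Rham cohomology}
In this section $Y$ is a smooth space, and $E_y$ denotes the restriction of a connection to the fiber over $y\in Y$.

\subsection{Relative discs}
\begin{lem}\label{spread}
Let $E$ be a connection near $\{y\}\times\Delta$ in $Y\times\mathbb A^1$. Let $0\to M_1\to E_y\to M_2\to0$ be exact, with $M_2$ and $\mathrm{Hom}(M_1,M_2)$ invertible along $J$. Then this sequence extends to an exact sequence $0\to E_1\to E\to E_2\to0$ of free connections on $Y'\times\Delta$, for some neighborhood $Y'$ of $y$. Moreover, $\partial$ is bijective on $E_2(U\times\Delta')$ for every reduced affinoid $U$ over $Y'$ and every annulus (resp.\ disc) $\Delta'\subset\Delta$ with radii in $J$.
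\end{lem}
\begin{proof}
Choose a basis of $E_y$ adapted to $M_1$. The image of $\cO_{Y,y}$ is dense in $\cH(y)$, and supremum norms over $Y'$ tend to the norms on the fiber as $Y'$ shrinks. So we can approximate this basis, and the two approximate inverses, over $Y'\times\Delta$. Write $(G_{ij})$ for the resulting block matrix of $\partial$. By the geometric series, the operator $\Theta(Z)=\partial Z+G_{22}Z-ZG_{11}$ is invertible. As the approximation improves, $\Theta^{-1}$ and $G_{12}$ stay bounded, while $G_{21}$ tends to $0$.

The graph of a matrix $Z$ is stable under $\partial$ if and only if $\Theta(Z)=ZG_{12}Z-G_{21}$. By the contraction principle this equation has a unique small solution. Let $E_1$ be its graph and put $E_2=E/E_1$. By uniqueness on the fiber, $(E_1)_y=M_1$. Since $Z$ is small, the geometric series still inverts $\partial$ on $E_2$ and on $\mathrm{Hom}(E_1,E_2)$, over each $U\times\Delta'$. Finally, a vector field on $Y'$ induces an $\cO$-linear map $E_1\to E_2$ commuting with $\partial$. This map is zero, so $E_1$ is a subconnection.
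\end{proof}

\begin{prop}\label{disc}
Let $X\to Y$ be smooth of relative dimension one, let $E$ be a connection on $X$, and let $x\mapsto y$ satisfy $d(\cH(x)/\cH(y))=0$. Then $x$ has an \'etale neighborhood $Y'\times\cD(r)$, with $Y'$ \'etale over $Y$, carrying an exact sequence of connections
$$0\to\mathrm{pr}^*E_0\to E\to E_2\to0$$
such that $\partial$ is bijective on $E_2(U\times\cD(r))$ for every reduced affinoid $U$ over $Y'$.
\end{prop}
\begin{proof}
A point $\bar x$ over $x$ in the geometric fiber is of type 1 or 4, so it has a disc as a neighborhood. After an \'etale extension of $Y$, a slightly smaller disc spreads out (\cite{Ber93}, Sections 3.6 and 3.7). So we may assume that $X$ is the product of $Y$ and a disc.

Let $r_0\ge0$ be the radius of $\bar x$. By (R2) we can choose $r_1>r_0$ such that the radii of optimal convergence of $E_y$ are constant on the open disc of radius $r_1$ containing $\bar x$, and none lies in $(r_0,r_1]$. After a further \'etale extension and a translation, this disc is $\cD_{\cH(y)}(r_1)$. Let $M_1$ be the trivial subconnection generated by the horizontal sections on it. For $|t(x)|<\rho<r_1$, the subsidiary radii of $M_2=E_y/M_1$ are constant and at most $r_0$. By (R3) and Lemma \ref{inverse}, $M_2$ is invertible along a closed interval $J\subset(|t(x)|,r_1)$ of positive width, with $\Delta$ a disc. So is $\mathrm{Hom}(M_1,M_2)$, which is a sum of copies of $M_2$. Apply Lemma \ref{spread}, and choose $r$ in the interior of $J$.

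The fiber of $E_1$ at $y$ is trivial. So, for any $h$, after shrinking $Y'$ the matrix of $\theta$ on some basis of $E_1$ has norm at most $p^{-h}$. The formal fundamental solution $\sum\Phi_nt^n$ with $\Phi_0=1$ then satisfies
$$|\Phi_n|(\max J)^n\le\prod_{i=1}^n\max(1,p^{-h}/|i|)\le p^{n/p^h}.$$
For large $h$ it converges on $Y'\times\cD(r)$. There $E_1$ is the pullback of $E_0=E_1|_{t=0}$.
\end{proof}

\subsection{Relative annuli}
The next proposition is the only step in the proof of finiteness which uses the non-Liouville condition.

\begin{prop}\label{annulus}
Let $y\in Y$ be Abhyankar, let $\rho$ be generic over $\cH(y)$, and let $E$ be a non-Liouville connection near the point $(y,\rho)$ of $Y\times\Gm$. Then there are a neighborhood $Y'$ of $y$ and an open interval $I\ni\rho$ with the following property. For every affinoid domain $U\subset Y'$ and every nonempty open interval $I'\subset I$, the restriction $E(U\times\cA(I))\to E(U\times\cA(I'))$ is bijective on the kernels and on the cokernels of $\theta$.
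\end{prop}
\begin{proof}
By (R1) and Lemmas \ref{inverse} and \ref{spread}, we may assume that $E$ is free on $Y_1\times\cA(J)$ and that $E_y$ satisfies the Robba condition near $J$. Let $e$ range over a basis. We shrink $J$ around $\rho$ without changing its name.

\emph{Step 1: nearby fibers satisfy the Robba condition.} Take $A$ and $N$ for $E_y$ as in Lemma \ref{decay}. For $n=0,1,-1,2,-2,\dots$ in turn, list the numbers $a+n$ with $a\in A$, each $N$ times. Call the sequence $(b_u)_{u\ge0}$, and put $Q_i=\prod_{u<i}(T-b_u)$. This sequence is equidistributed modulo $p^h$ with bounded discrepancy. Hence, at the Gauss point of each disc $|T-b|\le p^{-h}$ with $b\in\ZP$,
\begin{equation}\label{cap}
C_h^{-1}\kappa_h^i\le|Q_i|\le C_h\kappa_h^i,\qquad \kappa_h=|(p^h)!|^{1/p^h}.
\end{equation}
Note that $\kappa_h$ decreases to $\omega$. By Lemma \ref{decay}(2), on a smaller $J$ the norm of $Q_i(\theta)e$ on the fiber at $y$ is at most $C(\lambda\omega)^i$ for some $\lambda<1$. Its norm over $Y_1$ grows at most exponentially in $i$. Apply Lemma \ref{hadamard}(1) to each Laurent coefficient. We get $|Q_i(\theta)e|\le C\omega^i$ on $Y_2\times\cA(J)$ for an affinoid neighborhood $Y_2$ of $y$.

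Write $F_j=T(T-1)\cdots(T-j+1)=\sum_ic_{ji}Q_i$. The coefficient $c_{ji}$ is the sum of the finite residues of $F_j/Q_{i+1}$. The polynomials $F_j$ also satisfy \eqref{cap}, so $|c_{ji}|\le C'_h\kappa_h^{j-i}$. Therefore $|t^j\partial^je|\le C''_h\kappa_h^j$ on $Y_2\times\cA(J)$ for every $h$. This is the Robba condition for all fibers over $Y_2$.

\emph{Step 2: a uniform estimate.} Shrink $J$ again. The constant in \eqref{DR} depends only on the rank and on a bound for the matrix of $\theta$, so \eqref{DR} holds uniformly over $Y_2$. Apply Lemma \ref{hadamard}(2) to $Y_2$, obtaining a neighborhood $Y'$ and a finite set $Z\subset Y_2(K)$. From now on $A$ is the union of the exponents of the $E_z$, $z\in Z$, and $N$ is large enough for all of them. By hypothesis, $A$ consists of non-Liouville numbers.

Over a small polydisc around $z$, the Taylor series in the $Y$ directions identifies $E$ with the pullback of $E_z$. So the estimate of Lemma \ref{decay}(2) holds over a neighborhood of $Z$. Over $Y_2$ it holds with $e^{-\epsilon l}$ replaced by $l^m$, by \eqref{DR}. By Lemma \ref{hadamard}(2), it holds over $Y'$ for the sections $v=t^ne$, with a smaller $\epsilon$. By linearity it holds for all $v\in E(U\times\cA(J_2))$ and all $U\subset Y'$. Let $I$ be the interior of $J$.

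\emph{Step 3: a homotopy.} For large $l$ put
$$R_l=\prod_{a\in A}\ \prod_{-l\le n\le l,\ a+n\ne0}\Bigl(1-\frac T{a+n}\Bigr)^N,\qquad P_l=1-(1-R_l)^{N+1},\qquad G_l=\frac{1-P_l}T.$$
For fixed $a$ and $T\in\ZP$, the product of the $|a+n-T|$ occurring here is at most $Cl^2\omega^{2l}$. The product of the $|a+n|$ over $-l\le n\le l$, with the smallest factor omitted, is at least $\omega^{2l}$. If $a\notin\ZZ$, the smallest factor is at least $e^{-o(l)}$. Hence $\|R_l\|\le e^{o(l)}$. The same bound follows for $P_l$, and by \eqref{lip} for $G_l$.

The polynomials $G_{l+1}-G_l$ and $T^NP_l$ have degree $O(l)$ and vanish to order $N$ at all $a+n$ with $-l\le n\le l$. By Step 2, $G_l(\theta)$ converges to a continuous operator $G$ on $E(U\times\cA(I'))$, and $\Pi=1-\theta G=\lim P_l(\theta)$ satisfies $\theta^N\Pi=0$. Since $P_l\equiv1\bmod T^N$, $\Pi$ is a projector onto $H_{I'}:=\ker\theta^N$. On $\ker\Pi$, the operator $\theta$ has inverse $G$.

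It remains to show that $H_I\to H_{I'}$ is bijective. Its image is dense, because Laurent polynomials are dense and $\Pi$ is continuous. Choose $t_0\in K$ with $|t_0|\in I'$. The map $v\mapsto(\theta^jv|_{t=t_0})_{j<N}$ is a continuous injection of both modules into a finite $\cO(U)$-module. Submodules of that module are closed, so the two images agree.
\end{proof}

\subsection{Variation of the radius}
Let $X\to S$ be a smooth morphism of smooth spaces, let $E$ be a non-Liouville connection on $X$, and let $f_1,\dots,f_n\in\cO(X)$. For an affinoid domain $U\subset S$ and $r\in\RR^n_{>0}$, put
$$X(U,r)=\{x\in X\times_SU:\ |f_j(x)|<r_j\text{ for all }j\}.$$
For $\lambda=(U,r,r')$ with $r\le r'$, let $H^*_\lambda(X)$ be the hypercohomology of the pair $(X(U,r'),X(U,r))$ with coefficients in $E\otimes\Omega^\bullet_{X/S}$. We use the same notation for spaces \'etale over $X$. Fix an Abhyankar point $s\in S$ and a tuple $\rho\in\RR_{>0}^n$ generic over $\cH(s)$.

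\begin{prop}\label{local}
Every point $x$ over $s$ has an \'etale neighborhood $X'$ such that $H^*_\lambda(X')=0$ for all $U$ and all $r\le r'$ sufficiently close to $\rho$.
\end{prop}
\begin{proof}
We use induction on the relative dimension $e$. If some $|f_j(x)|>\rho_j$ there is nothing to prove, and the $f_j$ with $|f_j(x)|<\rho_j$ can be discarded after shrinking $X$. So we may assume that $n>0$, that the $f_j$ are units, and that $|f_j(x)|=\rho_j$.

\emph{Case 1: $d(\cH(x)/\cH(s))<e$.} Choose functions $g_1,\dots,g_e$ near $x$ such that the norms and residues of the first $e-1$ account for all of $d(\cH(x)/\cH(s))$. After a small perturbation they are \'etale coordinates over $S$. Apply Proposition \ref{disc} to $(g_1,\dots,g_{e-1}):X\to S\times\mathbb A^{e-1}$. On $Y'\times\cD(r_0)$, the neighborhood so obtained, $|f_j|$ is the pullback of $|f_j(\cdot,0)|$, because $f_j$ is a unit. The connection $E_0$ is contained in $E|_{t=0}$, so it is non-Liouville. By the Poincar\'e lemma on open discs and the bijectivity of $\partial$ on $E_2$, we have
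$$H^*_\lambda(Y''\times\cD(r_0),E)=H^*_\lambda(Y'',E_0)$$
for all $Y''$ \'etale over $Y'$. Now apply the induction hypothesis to $Y'\to S$.

\emph{Case 2: $d(\cH(x)/\cH(s))=e$.} Let $L$ be the completed algebraic closure of $\cH(s)$, and let $\bar x$ be a point over $x$ in the fiber over $L$. Choose $t_1,\dots,t_k$ whose norms form a basis of the free group $|\cH(\bar x)^\times|/|L^\times|$. Choose $w_1,\dots,w_{e-k}$ whose residues form a separating transcendence basis. After an \'etale extension of $S$ and a perturbation, these are \'etale coordinates over $S$ near $x$.

By the generalized stability theorem \cite{Kuh}, $\cH(\bar x)$ has no defect over the completion of $L(w,t)$, so it is unramified over it. The residue fields of $L(w,t)$ and $L(w)$ agree. So $\cH(\bar x)$ comes from a finite extension of the completion of $L(w)$. By Krasner's lemma, $\cH(x)$ lies in the completion of $L'(t)$ for a finite extension $L'$ of the completion of $\cH(s)(w)$. Hence $x$ has an \'etale neighborhood $(W\times\cA(B),(w_0,\tau))$. Here $W$ is smooth over $S$, $w_0$ is Abhyankar, $|\cH(w_0)^\times|/|\cH(s)^\times|$ is torsion, and $B$ is an open box around the tuple $\tau=|t(x)|$, which is generic over $\cH(w_0)$. We may shrink $W$ and $B$ freely.

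Each $f_j$ has a unique dominant term $u_jt^{m_j}$ at $(w_0,\tau)$. After shrinking, $u_j\in\cO(W)^\times$ and $|f_j|=|u_jt^{m_j}|$ everywhere. Since $\rho$ is generic, the $m_j\in\ZZ^k$ are linearly independent.

Apply Proposition \ref{annulus} to each $t_i$, with the remaining factors as base, and shrink $W$ and $B$ accordingly. Put $W_U=W\times_SU$. Let $\mathcal F$ be the derived direct image of $E\otimes\Omega^\bullet_{X/S}$ under the continuous map $W_U\times\cA(B)\to W_U\times B$. Shrinking one side of a box at a time, we see that
$$R\Gamma(W'\times B,\mathcal F)\longrightarrow R\Gamma(W'\times B',\mathcal F)$$
is an isomorphism for all open $W'\subset W_U$ and all nonempty open boxes $B'\subset B$. Taking stalks gives $\mathcal F=\mathrm{pr}^{-1}\mathcal G$, where $\mathcal G=R\mathrm{pr}_*\mathcal F$ on $W_U$.

Put $O_r=\{(w,b)\in W_U\times B:|u_j(w)|b^{m_j}<r_j\text{ for all }j\}$. By independence of the $m_j$, some $b\in B$ satisfies $|u_j(w_0)|b^{m_j}<\rho_j$ for all $j$. So, after shrinking $W$, the fibers of $O_r\to W_U$ are nonempty for all $r$ near $\rho$. They are open and logarithmically convex. By \cite{KS}, Proposition 3.3.9, $R\Gamma(O_r,\mathcal F)=R\Gamma(W_U,\mathcal G)$ for all these $r$. This is the assertion.
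\end{proof}

\begin{thm}\label{morse}
Suppose that $X$ is closed in $S\times\cD(R)$, that the $f_j$ are the coordinates of the polydisc, and that $\rho<R$. Then $H^*_\lambda(X)=0$ whenever $U$ lies in a sufficiently small neighborhood of $s$ and $r\le r'$ are sufficiently close to $\rho$.
\end{thm}
\begin{proof}
Let $\mathcal N$ range over the sets of all $\lambda$ with $U$ in a given neighborhood of $s$ and $r,r'$ in a given neighborhood of $\rho$. We claim that for each $x\in X$ and each open $X_1\ni x$, there are an open $X_2\ni x$ in $X_1$ and an $\mathcal N$ such that $H_\lambda^*(X_1)\to H^*_\lambda(X_2)$ is zero for all $\lambda\in\mathcal N$. This is clear if $x$ is not over $s$. Otherwise take $X'\to X_1$ as in Proposition \ref{local}, and an open $X''\subset X'$ which is finite \'etale onto a neighborhood $X_2$ of $x$. The map $H^*_\lambda(X_2)\to H_\lambda^*(X'')$ is injective by the trace, and $H^*_\lambda(X_1)\to H^*_\lambda(X'')$ factors through $H^*_\lambda(X')=0$. This proves the claim.

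Take a flabby resolution of the relative de Rham complex on $X\times_SU$, take its sheaves of sections with support in $X(U,r')\setminus X(U,r)$, and push them forward to $X$. We obtain a complex $\mathcal I_\lambda$ of flabby sheaves in degrees $\ge0$ whose sections on any open $X_1$ compute $H_\lambda^*(X_1)$. For small $\mathcal N$, all these sheaves are supported on one compact set. Put
$$\mathcal I=\varinjlim_{\mathcal N}\prod_{\lambda\in\mathcal N}\mathcal I_\lambda.$$
By the claim, the stalks of $\mathcal I$ are exact. On a compact Hausdorff space, sheaf cohomology commutes with filtered colimits. Hence $\varinjlim_{\mathcal N}\prod_{\lambda\in\mathcal N}H^i_\lambda(X)=0$. Choose a family of classes which is nonzero at each $\lambda$ with $H_\lambda^i(X)\ne0$. This family vanishes on some $\mathcal N$. Only finitely many $i$ occur, so the theorem follows.
\end{proof}

\section{The finiteness theorem}
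\subsection{Two lemmas of functional analysis}
In the situation of Theorem \ref{morse}, let $X[U,r]$ be the affinoid defined by $|f_j|\le r_j$ over $U$. Write $H^i[U,r]$ for its relative de Rham cohomology with coefficients in $E$.

\begin{lem}\label{kiehl}
Let $r<r'<R$. For every sufficiently small strictly affinoid neighborhood $U$ of $s$, the image of $H^i[U,r']\to H^i[U,r]$ is a finite $\cO(U)$-module.
\end{lem}
\begin{proof}
Choose $\rho$ generic over $\cH(s)$ with $r<\rho<r'$, and tuples $r^1<r^2<r^3<r^4$ in $|K^\times|^n$ close to $\rho$. The spaces $X(U,r^a)$ are quasi-Stein, so their cohomology is computed by global forms. Let $Z^a$ be the Banach module of $i$-cocycles on $X[U,r^a]$. Consider the Banach module of triples $(z,z',u)$ with $z\in Z^2$, $z'\in Z^3$ and $z-z'=\nabla u$ on $X[U,r^1]$. By Theorem \ref{morse} for $(U,r^2,r^4)$, the map $(z,z',u)\mapsto z$ is onto $Z^2$. The map $(z,z',u)\mapsto z'$ to $Z^2$ factors through the completely continuous restriction from $r^3$ to $r^2$. By the Schwartz--Kiehl theorem (\cite{Bos}, Section 6.4), the difference of the two maps has finitely generated cokernel. Its image dies in $H^i[U,r^1]$. So $H^i[U,r^2]\to H^i[U,r^1]$ has finitely generated image, and we conclude because $\cO(U)$ is Noetherian.
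\end{proof}

Let $\xi$ be the Gauss point of an affine space at a tuple of radii generic over $K$. The local ring $F$ at $\xi$ is a field. It is the union of the rings $F_\nu$ of a sequence of closed polyannuli shrinking to $\xi$. We allow dimension $0$, where $F=K$.

\begin{lem}\label{baire}
Let $\delta:C\to C'$ be the direct limit of a sequence of continuous maps $C_\nu\to C'_\nu$ of Banach $F_\nu$-modules. Suppose that its cokernel has a countable $F$-basis $(e_a)$. Then the coordinate forms $\lambda_a:C'\to F\subset\cH(\xi)$ are continuous on every $C'_\nu$.
\end{lem}
\begin{proof}
Lift the $e_a$ to $C'$. For each $b$ and each large $\mu$, consider the Banach space of $(v,u,c)\in C'_\nu\times C_\mu\times F_\mu^b$ with $v=\delta u+\sum_{a\le b}c_ae_a$ in $C'_\mu$. The images of these countably many spaces cover $C'_\nu$. By Baire's theorem and the open mapping theorem, one of them maps openly onto $C'_\nu$. Since $\lambda_a(v)=c_a$ for $a\le b$ and $\lambda_a(v)=0$ for $a>b$, the lemma follows.
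\end{proof}

\subsection{A uniform bound for Betti numbers}
Let $X$ be a smooth closed subspace, of pure dimension $d$, of an open polydisc of radius greater than $1$ with coordinates $x_1,\dots,x_n$. Let $E$ be a non-Liouville connection on $X$. Let $r$ range over the tuples generic over $K$ with all $r_j>1$ and close to $1$. For $\Lambda\subset\{1,\dots,n\}$ put
$$V_\Lambda=\{x\in X:\ |x_j|\le r_j\text{ for all }j,\ \ |x_j|=r_j\text{ for }j\in\Lambda\}.$$
This compact set lies over the Gauss point $\xi_\Lambda\in\mathbb A^\Lambda$ of radii $(r_j)_{j\in\Lambda}$. Let $F_\Lambda$ be the local ring at $\xi_\Lambda$. The projection $X\to\mathbb A^\Lambda$ is smooth along the fiber over any Abhyankar point, by generic smoothness in characteristic zero (\cite{Duc}, Theorems 6.3.7 and 10.3.7).

For $\Lambda\subset\Lambda'$, let $\cC(\Lambda,\Lambda')$ be the complex of germs of sections of $E\otimes\Omega^\bullet_{X/\mathbb A^\Lambda}$ along $V_{\Lambda'}$. Put
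$$h(\Lambda,\Lambda')=\sum_i\dim_{F_\Lambda}H^i(\cC(\Lambda,\Lambda')).$$

\begin{prop}\label{bound}
The numbers $h(\Lambda,\Lambda')$ are finite and bounded as $r\to(1,\dots,1)$.
\end{prop}
\begin{proof}
If $|\Lambda'|>d$, then $V_{\Lambda'}$ is empty. Put $e=d-|\Lambda|$.

\emph{Step 1: $h(\Lambda,\Lambda')$ is at most countable.} The functions $x_j$ $(j\notin\Lambda)$ and $x_j^{-1}$ $(j\in\Lambda'\setminus\Lambda)$ embed a neighborhood of $V_{\Lambda'}$ as a closed subspace of a relative open polydisc over a neighborhood of $\xi_\Lambda$. We may take this neighborhood smooth over the base. Then $H^i(\cC(\Lambda,\Lambda'))$ is the direct limit of a sequence of modules $H^i[U_\nu,r^\nu]$. By Lemma \ref{kiehl}, if the $U_\nu$ shrink fast enough, each of them has finitely generated image in the limit.

\emph{Step 2: the dimension of $H^e(\cC(\Lambda,\Lambda))$ is bounded.} Apply Lemma \ref{kiehl} at the Gauss point of radii $(1,\dots,1)$ in $\mathbb A^\Lambda$, with the functions $x_j$ $(j\notin\Lambda)$ and fixed radii $1<R'<R''$. We obtain a neighborhood $U$ and generators $z_1,\dots,z_b$ of the image of $H^e[U,R'']$ in $H^e[U,R']$. These do not depend on $r$. For $r$ near $1$, $U$ is a neighborhood of $\xi_\Lambda$ and $r_j<R'$.

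In the top degree $e$, every form is closed. Truncating series in the $x_j$ $(j\notin\Lambda)$ shows that every element of $\cC^e(\Lambda,\Lambda)$ is a limit, on some neighborhood of $V_\Lambda$, of $F_\Lambda$-linear combinations of forms defined on $X[U,R'']$. So a continuous $F_\Lambda$-linear form on $H^e(\cC(\Lambda,\Lambda))$ is determined by its values on $z_1,\dots,z_b$. By Step 1 and Lemma \ref{baire}, the coordinate forms of a basis are continuous. So the dimension is at most $b$.

\emph{Step 3: $h(\Lambda,\Lambda)\le\dim H^e(\cC(\Lambda,\Lambda))+\sum_{\Lambda'\supsetneq\Lambda}h(\Lambda,\Lambda')$.} For a coherent sheaf $\mathcal M$ near $V_\Lambda$, consider the complex of germs
$$\mathcal M(V_\Lambda)\to\bigoplus_{|\Lambda'\setminus\Lambda|=1}\mathcal M(V_{\Lambda'})\to\bigoplus_{|\Lambda'\setminus\Lambda|=2}\mathcal M(V_{\Lambda'})\to\cdots,$$
which starts in degree $0$. For the structure sheaf of the polydisc itself, the analogous complex is exact in degrees less than $n-|\Lambda|$, as one sees by sorting monomials according to the signs of their exponents. A vector bundle on $X$ near $V_\Lambda$ has a projective resolution of length $n-d$ over a product of closed discs and annuli. So its complex is exact in degrees less than $e$. Therefore the total complex of the $\cC(\Lambda,\Lambda')$, $\Lambda'\supset\Lambda$, has no cohomology in degrees less than $e$. Hence, for $i<e$, $H^i(\cC(\Lambda,\Lambda))$ injects into $H^{i+1}$ of the subcomplex formed by the terms with $\Lambda'\ne\Lambda$. This gives the inequality.

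\emph{Step 4: if $j\in\Lambda'\setminus\Lambda$ and $h(\Lambda\cup\{j\},\Lambda')$ is finite, then $h(\Lambda,\Lambda')\le2h(\Lambda\cup\{j\},\Lambda')$.} Put $M^i=H^i(\cC(\Lambda\cup\{j\},\Lambda'))$. The Gauss--Manin operator $\theta=x_j\partial/\partial x_j$ makes $M^i$ a differential module, of some finite rank $m_i$, over $F_{\Lambda\cup\{j\}}$. There are exact sequences
$$0\to M^{i-1}/\theta M^{i-1}\to H^i(\cC(\Lambda,\Lambda'))\to\ker(\theta|M^i)\to0.$$
The kernel of $\theta$ on $M^i$ has dimension at most $m_i$ over the field of constants $F_\Lambda$. The cokernel has countable dimension by Step 1. Choose a basis of $M^i$ and apply Lemma \ref{baire}. The coordinate forms of the cokernel are bounded on sections over each closed polyannulus around $\xi_{\Lambda\cup\{j\}}$. So they extend, coefficient by coefficient in $x_j$, to linearly independent forms as in Lemma \ref{coker}, with $L=\cH(\xi_\Lambda)$. Thus the cokernel also has dimension at most $m_i$.

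The proposition follows by descending induction on $|\Lambda|$. Use Step 4 when $\Lambda'\ne\Lambda$, and then Steps 2 and 3 when $\Lambda'=\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Assume (1). By the \v Cech spectral sequence, it suffices to prove (2) for a connected dagger affinoid $V$. Present $V$ inside a space $X$ as in Proposition \ref{bound}, to which $g$ extends. The pullback of $E$ to this space is non-Liouville. The cohomology of $V$ is the direct limit, as $r\to(1,\dots,1)$, of the cohomology of $\cC(\emptyset,\emptyset)$. These spaces have bounded dimension, so the limit is finite dimensional. Thus (1) implies (2), which clearly implies (3).

Before the last implication we record a consequence.

\begin{cor}\label{stein}
Let $X$ be a smooth closed subspace of a product of open discs, open annuli and affine lines, and let $E$ be non-Liouville. Then the differentials of the de Rham complex of $E$ on $X$ have closed image.
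\end{cor}
\begin{proof}
Exhaust $X$ by its intersections $V_\nu$ with products of closed discs and annuli. The spaces $H^i_\dR(V_\nu,E)$ are finite dimensional, so by the Mittag-Leffler argument $H^i_\dR(X,E)=\varprojlim H^i_\dR(V_\nu,E)$. By Lemma \ref{baire} with $F=K$, the map from closed forms on $X$ to each $H^i_\dR(V_\nu,E)$ is continuous. The exact forms are the intersection of the kernels of these maps.
\end{proof}

Now assume (3), and let $\gamma:\cA(I)\to X$ be a morphism. The proof of Corollary \ref{stein} uses only the finiteness on the $V_\nu$. So $\theta$ has closed image on the sections of $\gamma^*E$ over every open subannulus. The same holds for the Robba part at a generic radius, which is a direct summand. Lemma \ref{converse} gives (1). \qed

\section{Exponents of connections over $\Qb$}
In this section $K=\mathbb C_p\supset\Qb$. Varieties, their morphisms and their connections are defined over $\Qb$. We call such a connection non-Liouville if its analytification is.

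\subsection{Residues along annuli}
We use Philippon's zero estimate (\cite{Phi}, Th\'eor\`eme 2.1) in the following form. Let $G$ be a connected commutative algebraic group of dimension $g$, with a projective embedding. There is a constant $c_0$ with the following property. Let $W\subset\mathrm{Lie}\,G$ be a subspace and $\Sigma\subset G$ a finite subgroup. Suppose that a form of degree $D$, not zero on $G$, vanishes to order greater than $gT$ along $W$ at each point of $\Sigma$. Then some connected algebraic subgroup $G'\ne G$ satisfies
\begin{equation}\label{zero}
T^{\dim W/(W\cap\mathrm{Lie}\,G')}\cdot\#\bigl((\Sigma+G')/G'\bigr)\cdot\deg G'\le c_0D^{g-\dim G'}.
\end{equation}

\begin{thm}\label{trans}
Let $\alpha$ be an invariant $1$-form on a commutative algebraic group $G$, both defined over $\Qb$. Let $\chi:\Gm^\an\to G^\an$ be an analytic homomorphism, and write $\chi^*\alpha=\sigma\,dz/z$. Then $\sigma$ is non-Liouville.
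\end{thm}
\begin{proof}
\emph{Step 1: reductions.} Replace $G$ by $G\times\Gm$ and $\chi$ by $(\chi,\mathrm{id})$, so that $z$ becomes a character of $G$. Put $\beta=dz/z$. The roots of unity are Zariski dense in $\Gm^\an$ and go to torsion points. So the Zariski closure of the image of $\chi$ is defined over $\Qb$, and we may assume that it is $G$. Dividing by the largest connected subgroup on which $\alpha$ and $\beta$ both vanish, we may assume that this subgroup is trivial. If $\alpha$ is proportional to $\beta$, then $\sigma$ is algebraic. So assume that it is not; then $g=\dim G\ge2$.

Choose a basis $\partial_1,\dots,\partial_g$ of $\mathrm{Lie}\,G$ whose dual basis ends with $\alpha,\beta$. Suppose that $|\sigma-n|\le e^{-ch}$ for integers $n$ with $h=|n|_\infty$ arbitrarily large. The hyperplane $W=\ker(\alpha-n\beta)$ has the basis $\partial_1,\dots,\partial_{g-2},n\partial_{g-1}+\partial_g$. The vector $u=d\chi(z\,d/dz)$ lies within $e^{-ch}$ of $W\otimes K$.

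Fix a projective embedding of $G$, and put
$$\tau=\lfloor h^{1/2g}\rfloor,\qquad T=\tau^g,\qquad D=c_1\tau^{g-1},$$
where the integer $c_1$ is chosen so that at least $2T^{g-1}$ monomials of degree $D$ are linearly independent on $G$. Fix a prime $\ell>c_0c_1^g(5g)^{g-1}$, and let $\Sigma=\chi(\mu_\ell)$, a group of order $\ell$. Choose homogeneous coordinates with $X_0\ne0$ on $\Sigma$, and put $f_i=X_i/X_0$. These data are defined over a fixed number field. All constants below are independent of $n$.

\emph{Step 2: growth.} Write $\chi=(\varphi_0:\varphi_1:\cdots)$ with the $\varphi_i$ analytic on $\Gm$ and without common zero. Let $\mu(x)$ be the logarithm of their supremum on $e^{-x}\le|z|\le e^x$. Duplication on $G$ is given generically by forms $Q_i$ of some degree $q$. Then $Q_i(\varphi(z))=\psi(z)\varphi_i(z^2)$, with $\psi$ analytic and, by Zariski density, nonzero. Bounding the Gauss norms of $\psi$ from below by one monomial gives $\mu(2x)\le q\mu(x)+C(1+x)$. Hence $\mu(x)\le C(1+x)^\kappa$ for some $\kappa$.

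The functions $f_i(x+y)$ on $G\times G$ are quotients of bihomogeneous forms, with a common denominator which does not vanish on $\Sigma\times\{0\}$. Substituting $x=\chi(z)$ and $y=\exp w$, for $w$ in a small fixed polydisc, we get
$$f_i(\chi(z)+\exp w)=\Phi_i(z,w)/\Phi_0(z,w).$$
Here the $\Phi_i$ are analytic, $\Phi_0(\zeta,0)\ne0$ for $\zeta\in\mu_\ell$, and $\log|\Phi_i|\le C(1+x)^\kappa$ on $e^{-x}\le|z|\le e^x$.

\emph{Step 3: the auxiliary function.} Let $\Delta$ range over the products of at most $T$ elements of our basis of $W$. The values on $\Sigma$ of $\Delta$ applied to the monomials of degree at most $D$ in the $f_i$ have a common denominator at most $C^T$, and conjugates bounded by $(ChT)^T$ (\cite{Lan}, Chapter III). By Siegel's lemma, there is a polynomial $\phi$ of degree at most $D$ in the $f_i$, not zero on $G$, which vanishes to order $T$ along $W$ at the origin. Its coefficients are algebraic integers with conjugates bounded by $h^{CT}$. By the product formula, there is $C_1$ such that
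\begin{equation}\label{liou}
\Delta\phi(P)=0\quad\text{or}\quad|\Delta\phi(P)|\ge h^{-C_1T}\qquad(P\in\Sigma).
\end{equation}

\emph{Step 4: extrapolation.} Put $\epsilon=h^{-4C_1-4}$. Let $w\in W\otimes K$ with $|w|\le\epsilon$, and consider the analytic function $\Psi(z)=\Phi_0(z,w)^D\phi(\chi(z)+\exp w)$ on $\Gm$. On $\epsilon^2\le|z|\le\epsilon^{-2}$ we have $\log|\Psi|\le CD(\log h)^\kappa\le T$ for large $h$.

If $|z-1|\le\epsilon$, then $\chi(z)+\exp w=\exp(u\log z+w)$. The vector $u\log z+w$ lies within $e^{-ch}$ of a vector of $W\otimes K$ of norm at most $C\epsilon$. The function $\phi\circ\exp$ is bounded by $C^D$ on a fixed polydisc. Hence $|\Psi(z)|\le C^T\max(\epsilon^T,e^{-ch})=C^T\epsilon^T$, since $T\log h=o(h)$.

By \eqref{two} with $\delta=1/2$, we get $|\Psi|_1\le C^T\epsilon^{T/2}$. So $|\phi(P+\exp w)|\le C^T\epsilon^{T/2}$ for $P\in\Sigma$ and all such $w$. If $\Delta$ has order at most $T/4$, Cauchy's inequality gives $|\Delta\phi(P)|\le C^T\epsilon^{T/4}$. For large $h$, \eqref{liou} forces $\Delta\phi(P)=0$.

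\emph{Step 5: contradiction.} We obtain $G'$ satisfying \eqref{zero} with $T/5g$ in place of $T$. If $\mathrm{Lie}\,G'\not\subset W$, this contradicts $T/D\to\infty$. If $G'=0$, it contradicts the choice of $\ell$, because $D^g=c_1^gT^{g-1}$. So $G'\ne0$, and $\alpha=n\beta$ on $G'$. By Step 1, the character $z$ has finite kernel on $G'$. Thus $G'$ is a one dimensional torus, and \eqref{zero} gives $\deg G'\le CD\le Ch^{1/2}$.

Let $a$ be a primitive cocharacter of the maximal torus of $G$ with image $G'$. Then $\alpha(a)=n\beta(a)$, and $\beta(a)$ is a nonzero integer. Taking a complex absolute value gives $\|a\|\ge h/C$. On the other hand, the $i$-th coordinate of the maximal torus has degree $|a_i|_\infty$ on $G'$, and near the origin it is a quotient of two fixed forms. So $\|a\|\le C\deg G'$ by B\'ezout's theorem. This is impossible for large $h$.
\end{proof}

\begin{cor}\label{residue}
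Let $\alpha_0$ be a regular $1$-form on a smooth curve $Y$ over $\Qb$, and let $\gamma:\cA(I)\to Y^\an$ be a morphism. Then the residue of $\gamma^*\alpha_0$ is non-Liouville.
\end{cor}
\begin{proof}
The form $\alpha_0$ is the pullback of an invariant form $\alpha$ on a generalized Jacobian $G$ (\cite{Ser}, Chapter V). Regard $\gamma$ as a map to $G^\an$, and rescale $t$ so that $1\in I$. The pullback of the Maurer--Cartan form is $u\,dt/t+dH$, where $u\in\mathrm{Lie}\,G\otimes K$ and $H$ is analytic. The residue is $\alpha(u)$. Shrink $I$ to $(R^{-1},R)$ so that $H$ is bounded, and take a power $q$ of $p$ such that $\exp(qH)$ is defined.

Let $\chi$ be the translate of $q\gamma-\exp(qH)$ with $\chi(1)=0$. It pulls the Maurer--Cartan form back to $qu\,dt/t$. So $\chi(tt')=\chi(t)+\chi(t')$ wherever both sides are defined. In particular $2\chi(-t)=2\chi(t)$, so the formula $\chi(t^2)=2\chi(t)$ extends $\chi$ to the interval $(R^{-2},R^2)$. Iterating gives a homomorphism $\Gm^\an\to G^\an$. Apply Theorem \ref{trans} to $\alpha/q$.
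\end{proof}

\subsection{Direct images}
\begin{lem}\label{approx}
Let $E$ be a connection on a smooth variety $S$, and let $U\subset S$ be dense and open. Let $\gamma:\cA(I)\to S^\an$ be a morphism, and let $\rho\in I$ be generic. After shrinking $I$ around $\rho$, there are a smooth affine curve $Y$, a morphism $Y\to U$ and an open immersion $\cA(I)\to Y^\an$, such that $t$ comes from a function on $Y$ and the pullback of $E$ to $\cA(I)$ is isomorphic to $\gamma^*E$.
\end{lem}
\begin{proof}
The local ring $F$ at $|t|=\rho$ is a henselian field in which $\Qb[t^{\pm1}]$ is dense, and $\gamma$ gives a point of $S(F)$. Choose \'etale coordinates on a Zariski neighborhood $S'$ of its image. Approximate their values by elements of $\Qb[t^{\pm1}]$, avoiding the closure of the image of $S'\setminus U$. Hensel's lemma gives $\gamma'\in U(F)$ close to $\gamma$ and algebraic over $\Qb(t)$. If $\gamma'$ is close enough, the Taylor isomorphism $\gamma^*E\cong\gamma'^*E$ converges near $\rho$. The coordinates of $\gamma'$ generate over $\Qb(t)$ the function field of a curve $Y$, which we take \'etale over the $t$-line. The map $\cA(I)\to Y^\an$ is a section of this \'etale map, hence an open immersion.
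\end{proof}

In particular, the non-Liouville property can be tested on any dense open subvariety.

\begin{prop}\label{rankone}
Every rank one connection on a smooth variety over $\Qb$ is non-Liouville.
\end{prop}
\begin{proof}
By Lemma \ref{approx}, we may assume that it is $d+\alpha_0$ on a curve. If its pullback to an annulus satisfies the Robba condition, then by Theorem \ref{fuchs} its exponent is congruent modulo $\ZZ$ to the residue of $\alpha_0$. Apply Corollary \ref{residue}.
\end{proof}

Let $f:X\to S$ be a smooth morphism of smooth varieties, and let $E$ be a connection on $X$. We recall the theorems of Andr\'e and Baldassarri (\cite{AB}, Chapter III, and Chapter IV, Section 6). Over a dense open subvariety of $S$, the de Rham direct images $R^if_*E$ are connections, they commute with base change, and their analytifications are the analytic de Rham direct images of $E^\an$. No regularity of $E$ is needed.

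\begin{thm}\label{GM}
If $E$ is non-Liouville, then so is each $R^if_*E$ on this open subvariety.
\end{thm}
\begin{proof}
By Lemma \ref{approx} and base change, we may assume that $S$ is an affine curve, and consider only a small open annulus $\cA(I)\subset S^\an$ around a generic radius $\rho$. We may remove finitely many points of $S$ and shrink $I$. By the \v Cech spectral sequence we may assume that $X$ is affine. We may also assume that $M=R^if_*E$ has a basis represented by algebraic relative cocycles $z_a$, and that the comparison theorem holds over $S$.

Put $X_I=(f^\an)^{-1}(\cA(I))$. By the comparison theorem and the Gauss--Manin exact sequence, the continuous map $\sum g_a[z_a]\mapsto\sum g_a\,(dt/t)\wedge z_a$ induces an injection
$$M(\cA(I))/\theta M(\cA(I))\hookrightarrow H^{i+1}_\dR(X_I,E^\an).$$
The target is separated by Corollary \ref{stein}. So $\theta$ has closed image on $M$, and hence on its Robba part, for all small $I\ni\rho$. Now apply Lemma \ref{converse}.
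\end{proof}

\begin{defn}\label{origin}
A connection on a smooth variety is \emph{of rank one origin} if, on some dense open subvariety $U$, it is a successive extension of subquotients of connections $R^if_*\mathcal L$, where $f:X\to U$ is smooth and $\mathcal L$ is a rank one connection on $X$.
\end{defn}

\begin{proof}[Proof of Theorem \ref{main2}]
The first assertion follows from Proposition \ref{rankone} and Theorem \ref{GM}. By the K\"unneth formula, connections of rank one origin are stable under tensor products. They are stable under duals, because $E^\vee\cong\bigwedge^{m-1}E\otimes(\det E)^\vee$ for $E$ of rank $m$. So $E\otimes E^\vee$ is non-Liouville. If $M\subset\gamma^*E^\an$ satisfies the Robba condition and has exponent $A$, then $M\otimes M^\vee$ is a subquotient of the pullback of $E\otimes E^\vee$, with exponent $A-A$. Thus $A$ has non-Liouville differences.
\end{proof}

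\begin{eg}
The following connections over $\Qb$ are of rank one origin.
\begin{enumerate}[(1)]
\item Connections whose differential Galois group has solvable identity component. Indeed, for a finite \'etale cover $q$ of a dense open subvariety, $q^*E$ is a successive extension of rank one connections, and $E\subset q_*q^*E$.
\item The Gauss--Manin connections of the integrals $\int e^{g}\prod g_i^{c_i}\,\eta$, with $g$ and the $g_i$ algebraic functions, $\eta$ an algebraic form, and $c_i\in\Qb$.
\item Irreducible rigid connections on open subvarieties of $\mathbb P^1$, regular or not. By \cite{Kat,Ari} they arise from rank one connections by M\"obius maps, rank one twists and Fourier transforms. The Fourier transform is exact, and it sends a direct image of $\mathcal L$ under $f:X\to\mathbb A^1$ to a direct image of $\mathcal L\otimes e^{fy}$.
\end{enumerate}
\end{eg}

We do not know whether every connection over $\Qb$ is non-Liouville; the general Heun equation, for example, is not covered. By Theorem \ref{main} and Lemma \ref{approx}, a positive answer on curves would give finiteness for all connections over $\Qb$ in all dimensions.

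\end{document}
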